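\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\Pset}{\mathfrak{P}}
\newcommand{\Lab}{\mathcal{L}}
\newcommand{\crn}{\operatorname{cr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A Ratio Limit Theorem for Prime Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\ell_n$ be the number of prime links with crossing number $n$. We prove that the ratio $\ell_{n+1}/\ell_n$ converges, with error $O(n^{-1/13})$. In particular, $\ell_n$ is strictly increasing from some point on, and $\sqrt[n]{\ell_n}$ has a limit. The proof inserts into a link many tangles that can be recovered from its canonical decomposition, and then exchanges these tangles at the price of one crossing each.

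\smallskip
\noindent\textbf{Keywords:} prime link, crossing number, tangle, ratio limit theorem.
\end{abstract}

\maketitle

\section{Introduction}
A link in $S^3$ is prime if it is not the unknot, is not split, and is not a non-trivial connected sum. Let $\ell_n$ be the number of prime links (knots included) with crossing number exactly $n$. As in the tables, links are unoriented and are taken up to homeomorphism of $S^3$.

C.~Ernst and D.~Sumners~\cite{ES87} showed that $\ell_n$ grows at least exponentially, and D.~Welsh~\cite{W92} gave an exponential upper bound. The count of alternating links by C.~Sundberg and M.~Thistlethwaite~\cite{ST98} and an estimate of A.~Stoimenow~\cite{S04} give
\begin{equation}\label{eq: known}
6.14<\liminf_{n\to\infty}\sqrt[n]{\ell_n}\leq\limsup_{n\to\infty}\sqrt[n]{\ell_n}<10.4.
\end{equation}
A survey of this enumeration problem can be found in~\cite[Section~5.3]{L16}.

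These bounds leave two basic questions unanswered. Does $\sqrt[n]{\ell_n}$ converge? Is $\ell_{n+1}$ greater than $\ell_n$? The first goes back to~\cite{W92}, and the second appears, for knots, among the unsolved questions in~\cite{A94}. A common tool for such questions is a pattern theorem, introduced by H.~Kesten~\cite{K63} for self-avoiding walks. Pattern theorems are known for knot diagrams and alternating knots~\cite{C16,C18}, and ratio limits are known for lattice clusters~\cite{M99} and closed meanders~\cite{A26}. In those settings the size of an object can be read from its picture. For a general link, a local change of a minimal diagram may destroy minimality, and changes at different places may give the same link.

In this paper, we prove that there is a constant $\lambda$ such that
$$
\frac{\ell_{n+1}}{\ell_n}=\lambda+O\left(n^{-1/13}\right)
$$
(Theorem~\ref{thm: main}). This answers the first question, and it answers the second for all large $n$ (Corollary~\ref{cor: main}). Our argument does not settle the same questions for knots alone (see Remark~\ref{rmrk: knots}).

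The method comes from Yu.~Belousov's factorization of meanders into snakes and irreducible meanders~\cite{B21}. There, in an argument obtained jointly with A.~Malyutin, snakes are inserted at many places at once, and uniqueness of the factorization allows one to count the results. For links we use the decomposition of F.~Bonahon and L.~Siebenmann~\cite{BS87}. Stacks of parallel rings play the role of snakes, and one fixed hyperbolic piece plays the role of an irreducible meander. We also use the soluble crossings of Belousov and Malyutin~\cite{BM19}. The final exchange of two patterns is modelled on Kesten's.

Section~\ref{sec: definitions} introduces the tangles that we insert, and Section~\ref{sec: decomposition} shows how to recover them. In Section~\ref{sec: growth} we count prime links up to a subexponential factor. In Section~\ref{sec: switches} we find many copies of our tangles in a typical prime link, and in Section~\ref{sec: asymptotics} we deduce the main theorem.

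\section{Basic definitions}\label{sec: definitions}
We work in the piecewise linear category. The letter $C$ denotes absolute constants, not always the same. Let $\Pset_n$ be the set of prime links $L$ with crossing number $\crn(L)\leq n$, and let $P_n=|\Pset_n|$. A prime link $L$ has only connected diagrams and at most $\crn(L)$ components.

\begin{definition}
A \emph{pair} $(M,T)$ consists of a manifold $M$, obtained from $S^3$ by removing finitely many open balls, and a properly embedded compact $1$-manifold $T$. If $M$ is a ball, the pair is a \emph{tangle}. A ball in $M$ is \emph{trivial} if it meets $T$ in one unknotted arc or not at all.

The pair is \emph{irreducible} if each sphere in the interior of $M$ that meets $T$ transversely in at most two points bounds a trivial ball. It is \emph{prime} if, in addition, each boundary sphere meets $T$ in four points and is incompressible, that is, no disk in $M\setminus T$ separates two of these points from the other two.
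\end{definition}

We often use the following standard consequence of the innermost disk argument (see~\cite{L81} for two tangles): \emph{gluing prime pairs along boundary spheres gives a prime pair, in which these spheres are incompressible}. When we count tangles, their endpoints are numbered and they are taken up to isotopy fixed on the boundary.

\subsection{Soluble crossings}
Orient a diagram of a link $L$. Each of its edges gives a Wirtinger generator of $G(L)=\pi_1(S^3\setminus L)$. A \emph{curve} is a simple closed curve in the projection sphere that is transverse to the diagram. Its \emph{length} is the number of intersection points.

\begin{definition}
A crossing or a curve is \emph{soluble} if the generators of all edges meeting it are equal in $G(L)$, and \emph{insoluble} otherwise.
\end{definition}

Equal generators belong to the same component, so this does not depend on the orientation. Each diagram of a prime link has an insoluble crossing, because the group is not cyclic (compare~\cite[Lemma~1]{BM19}).

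\subsection{Blocks, and the insertion of blocks}
Let $X$ be the tangle formed by two strands with one crossing and a small circle around two adjacent ends. We call this circle a \emph{ring}.

For $i\geq1$ and $j\geq0$, the \emph{stack} $S(i,j)$ is obtained from $X$ by taking $i+j$ untwisted parallel copies of the ring and replacing $j$ of them by their $(2,3)$-cables. It contains $i$ rings and $j$ trefoils, and it has a diagram with $1+4i+11j$ crossings.

For each prime link $\Lambda$ we fix a tangle $\tau(\Lambda)$ as follows. Take an insoluble crossing of a minimal diagram of $\Lambda$, and a small circle around two adjacent edges there, one incoming and one outgoing. This circle represents a non-trivial element of $G(\Lambda)$ with exponent sum zero, so it is not homotopic to a power of a meridian. Put the diagram next to $X$, and join the circle by a short band to a parallel copy of the ring. Take two parallel copies of the resulting unknot, and call them \emph{ties}. The tangle $\tau(\Lambda)$ consists of $X$, $\Lambda$ and the ties. It has a diagram with at most $\crn(\Lambda)+C$ crossings.

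\begin{lemma}\label{lem: prime tangles}
The tangles $S(i,j)$ and $\tau(\Lambda)$ are prime.
\end{lemma}
\begin{proof}
A ring links both strands, so the boundary is incompressible. Let $B$ be a ball whose boundary meets the tangle in at most two points. These points lie on one component, so $B$ meets at most one strand. Hence $B$ contains no ring, no tie, and no trefoil of a stack.

Suppose that the tangle is a stack, or that $B$ misses $\Lambda$. Then $B$ contains at most one arc and nothing else. The arc is unknotted if it lies on a strand, a ring or a tie. A trefoil is a closed braid in the complement of a strand, which is a solid torus. In the universal cover this braid becomes two straight lines, so an arc of a trefoil in $B$ is unknotted too.

Suppose that $B$ meets $\Lambda$. Some tie misses $B$. If $\partial B$ misses $\Lambda$, then $\Lambda\subset B$ and this tie is null-homotopic in $S^3\setminus\Lambda$, which is false. So $\partial B$ meets $\Lambda$ twice, and $B$ meets nothing else. The complementary ball in $(S^3,\Lambda)$ contains the tie and therefore is not trivial. Thus $B$ is trivial.
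\end{proof}

Take three mutually orthogonal great circles $\alpha_1,\alpha_2,\alpha_3$ in the projection sphere, and remove from $S^3$ small balls around their six intersection points. We call this pair the \emph{shell}. As an orbifold with cone angle $\pi$ along the arcs, its interior is the double of the regular ideal octahedron. So the shell is hyperbolic of finite volume, and in particular prime.

\begin{definition}
A \emph{block} is a tangle obtained from the shell by leaving one point of $\alpha_1\cap\alpha_2$ open and filling the other five balls with tangles of the form $S(i,j)$ or $\tau(\Lambda)$. The block is \emph{plain} if all five are copies of $X=S(1,0)$.
\end{definition}

Blocks are prime. A block has two strands, which run along $\alpha_1$ and $\alpha_2$, while $\alpha_3$ becomes a closed component. In any link containing the block, the component of each strand has linking number $\pm1$ with a ring of the block, namely a ring that this strand shares with $\alpha_3$.

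By a \emph{graph} we mean a link with finitely many double points, called vertices. Each vertex has a ball identified with the standard ball containing two horizontal diameters. A graph is \emph{prime} if removing these balls leaves a prime pair. In that case, inserting blocks in place of the balls gives a prime link.

\section{Decomposition}\label{sec: decomposition}
\subsection{Preliminary lemmas}
\begin{lemma}\label{lem: group}
A prime link is determined by its group together with the conjugacy classes of meridians. At most $C^x$ prime links have a diagram with at most $x$ insoluble crossings.
\end{lemma}
\begin{proof}
The first statement is standard. Apart from the Hopf link, which is recognized by its group, we argue as follows. If the centralizer of a meridian were larger than its peripheral subgroup, the meridian would be a fiber of a Seifert piece of the exterior~\cite{JS79}. This would give an essential annulus bounded by two meridians, contrary to primality. So the meridians determine the peripheral subgroups. By Waldhausen's theorem~\cite{W68}, an isomorphism preserving the peripheral structure is induced by a homeomorphism of exteriors. It preserves meridians, and so extends to $S^3$.

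For the second statement, contract all edges joining soluble crossings, deleting those that become loops. We get a connected plane map with at most $4x$ edges. Record the directions of its edges, the insoluble crossings, and their over-strands. The group is given by the Wirtinger relations at these crossings and by the equality of all generators at each other vertex. The number of such decorated maps is at most $C^x$.
\end{proof}

\begin{lemma}\label{lem: soluble}
If a curve in a diagram of a prime link $L$ is soluble, then all generators on one of its two sides are equal.
\end{lemma}
\begin{proof}
We may assume that the curve meets the diagram. Let $\mu$ be the common generator. Then $G(L)=G_1*_{\langle\mu\rangle}G_2$, where $G_i$ is the group of the tangle on the $i$th side with its boundary generators identified. Map the exterior of $L$ to the corresponding graph of aspherical spaces, so that the preimage of the middle circle is the punctured vertical sphere over the curve.

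By a homotopy of this map, compress the preimage and remove its sphere components (see~\cite[Lemma~6.5]{H76}). The remaining components are incompressible, have cyclic groups, and are bounded by meridians. So they are annuli, and by primality they are boundary-parallel. One complementary region therefore carries all of $G(L)$. Thus the splitting is trivial, and some $G_i$ equals $\langle\mu\rangle$. Its generators have exponent sum one, so they equal $\mu$.
\end{proof}

\subsection{Uniqueness of blocks}
A \emph{block in a link} $L$ is a ball $\beta$ with a homeomorphism of $(\beta,\beta\cap L)$ onto a block. Its \emph{marking} is the restriction of this homeomorphism to the six spheres of the shell, up to isotopy. The block is \emph{small} if it meets fewer than half of the components of $L$.

\begin{prop}\label{prop: unique}
For each prime link $L$ there is a finite family of disjoint spheres with the following properties.
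\begin{enumerate}
\item Any collection of disjoint small blocks can be moved by an isotopy of $(S^3,L)$ so that the spheres of their shells belong to this family. In this position, a given ball carries at most $C$ markings.
\item Removing such a collection leaves a prime pair.
\item If two small blocks are in this position, and their numbers of closed components differ by at most four, then their balls coincide or are disjoint.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\beta$ be a small block. A compressing disk for $\partial\beta$ outside $\beta$ would cut the outside into two balls with two endpoints each. Both would be trivial, since their complements contain closed components. Then $\beta$ would meet every component of $L$. So all six spheres of the shell are incompressible. A trivial ball cannot contain a block, and (2) follows.

Regard $(S^3,L)$ as an irreducible orbifold with cone angle $\pi$. By~\cite{BS87}, there is a minimal family of disjoint incompressible tori and four-pointed spheres that cuts it into Seifert and atoroidal pieces, and this family is unique up to isotopy. We take its spheres. Given disjoint small blocks, extend the boundaries of their shells to such a cutting and discard superfluous surfaces. A shell is hyperbolic, so it cannot lie in a Seifert piece, and an atoroidal piece containing it differs from it by collars. Thus the shells are pieces of the canonical decomposition.

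Two markings of one ball differ by a self-homeomorphism of the shell. By Mostow--Prasad rigidity, it acts on the orbifold group as one of finitely many isometries does, up to conjugation. This determines its outer action on the cusp groups, and hence its isotopy class on the four-pointed spheres. We obtain (1).

Two distinct balls bounded by spheres of the family are disjoint, are nested, or cover $S^3$. Smallness excludes the last case. If they are nested, the inner one lies in one of the five fillings of the outer one. The outer block then has at least five more closed components: $\alpha_3$ and a ring in each other filling. This proves (3).
\end{proof}

We always keep small blocks in this position. By (2), replacing disjoint small blocks by other blocks preserves primality.

\subsection{Frames}
Let a link lie in the projection sphere away from its crossings. Adding a curve $\gamma$ that meets it gives a graph, and we call $\gamma$ a \emph{frame}. When we insert blocks at its vertices, the strand $\alpha_1$ runs along $\gamma$.

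A \emph{wall} is a sphere that meets the graph exactly in $\gamma$ and meets each vertex ball on $\gamma$ in the standard vertical disk, with the upper halves of all these disks in one hemisphere. The vertical sphere over $\gamma$ is a wall.

\begin{lemma}\label{lem: wall}
Let $\gamma$ be a frame in a graph $\Theta$, and suppose that deleting the edges of $\gamma$ leaves a non-split graph $\Theta_0$. Then the wall is unique up to isotopy fixing $\Theta$. In particular, $\Theta$ with its vertex balls determines the tangles on the two sides of $\gamma$.
\end{lemma}
\begin{proof}
Push $\Theta_0$ slightly down at the vertices on $\gamma$, and consider the infinite cyclic cover of the complement of the unknot $\gamma$. The lifts of the upper hemisphere of a wall cut it into slabs, each containing one copy of $\Theta_0$. Since $\Theta_0$ is non-split, this partition of its preimage into copies is the same for all walls.

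For each of two walls, take the lift that separates two given consecutive copies. Over each vertex ball both lifts contain the half-disk lying between the arcs of these copies. Therefore the walls do not twist relative to each other along any edge of $\gamma$, and we can make them agree near $\gamma$. What remains of them is two pairs of disjoint disks with the same boundary in the exterior of $\Theta$. This exterior is irreducible, so the pairs are isotopic.
\end{proof}

\begin{lemma}\label{lem: frames}
Adding disjoint insoluble curves as frames to a diagram of a prime link $L$ gives a prime graph.
\end{lemma}
\begin{proof}
Take a sphere that misses the vertex balls and meets the graph at most twice. If it misses $L$, then one of its sides misses $L$ and contains at most an arc of an unknotted frame. If it meets $L$, then one side $B$ is trivial for $L$. Were there a vertex in $B$, the whole frame through it would lie in $B$. As $\pi_1(B\setminus L)$ is cyclic, this frame would be soluble. So in both cases the sphere bounds a trivial ball.

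A compressing disk at a vertex $v$ of a frame $\gamma$ gives a sphere meeting the graph only at $v$, with two edges on each side. Then $\gamma\setminus v$ lies on one side. Since $L$ is non-split, all of $L\setminus v$ lies on the other. But $\gamma$ meets $L$ at least twice.
\end{proof}

\begin{lemma}\label{lem: tangles}
The number of irreducible tangles with $b\geq4$ endpoints and at most $m$ crossings is at most $(C(m+b))^{2b}P_{m+Cb}$.
\end{lemma}
\begin{proof}
Let $T$ be such a tangle. Draw two concentric frames across its ends, $\gamma$ inside $\gamma'$, and join the ends in consecutive pairs outside $\gamma'$. We get a graph $\Theta$ with $2b$ vertices. Its edges outside $T$ form a plane graph $W$, which is $3$-connected because it contains the prism over a $b$-gon.

A sphere meeting $\Theta$ at most twice has all vertices on one side. The ball $B$ on the other side meets at most one edge, so it misses a spanning tree of $W$. The exterior of this tree is obtained from $T$ by attaching trivial one-strand tangles along disks that miss the strands. It is irreducible, so $B$ is trivial. There is no compressing disk at a vertex $v$, because $W\setminus v$ is connected and contains at least three of the edges at $v$. Thus $\Theta$ is prime. The same argument with a spanning path of $\gamma'$ shows that deleting the edges of $\gamma$ leaves a non-split graph.

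Insert plain blocks at the vertices. This gives a link in $\Pset_{m+Cb}$ with at least $48$ components. A plain block meets at most eight components, so all its plain blocks are small. By Proposition~\ref{prop: unique} they are disjoint, and there are at most $m+Cb$ of them. An ordered list of $2b$ marked blocks recovers $\Theta$, and Lemma~\ref{lem: wall} recovers $T$.
\end{proof}

\section{The growth rate}\label{sec: growth}
Put $\lambda=\limsup\sqrt[n]{P_n}$. By~\eqref{eq: known}, we have $6.14<\lambda<10.4$.

\begin{thm}\label{thm: growth}
For all $n\geq2$,
$$
\lambda^ne^{-C\sqrt n\log n}\leq P_n\leq n^C\lambda^n.
$$
\end{thm}
\begin{proof}
Let $f(n)=\log P_n-n\log\lambda$, so that $\limsup f(n)/n=0$. Gluing $\tau(\Lambda)$ to $\tau(\Lambda')$ gives a prime link. Deleting at most eight of its components leaves the split union of $\Lambda$ and $\Lambda'$. Hence there is an integer $d$ such that
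\begin{equation}\label{eq: super}
f(m+m'+d)\geq f(m)+f(m')-C\log(m+m')\qquad(m,m'\geq2).
\end{equation}
Let $m_0=m$ and $m_{j+1}=2m_j+d$. Then $f(m_j)\geq2^j(f(m)-C\log m)$ and $m_j\leq2^j(m+d)$. This forces $f(m)\leq C\log m$, which is the upper bound.

By Lemma~\ref{lem: group} and~\eqref{eq: known}, there is $\varepsilon>0$ such that, for large $n$, at least half of the links in $\Pset_n$ have a minimal diagram with at least $\varepsilon n$ insoluble crossings. Take such a diagram. Triangulate the sphere with $O(n)$ triangles, so that each edge meets the diagram $O(1)$ times and each triangle contains $O(1)$ crossings. Weight the triangles by their numbers of insoluble crossings. Miller's theorem~\cite{M86} gives a simple cycle with $O(\sqrt n)$ edges and at most $2/3$ of the weight on each side. So there is a curve of length $b=O(\sqrt n)$ with at least $\varepsilon n/3$ insoluble crossings on each side.

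Both resulting tangles are irreducible. Indeed, suppose that one contained a non-trivial ball with at most two endpoints. The complementary ball would be trivial and would contain the other tangle, making all its crossings soluble. Also $b\geq4$, since an irreducible tangle with two endpoints is trivial. The two tangles determine the link.

Put $E(n)=\sqrt n\log n$ and $\delta=\varepsilon/4$. By Lemma~\ref{lem: tangles}, for each large $n$ there are $n_1,n_2\in[\delta n,(1-\delta)n]$ such that
$$
n\leq n_1+n_2\leq n+C\sqrt n,\qquad f(n)\leq f(n_1)+f(n_2)+CE(n).
$$
For large $n$, the ratio $(E(n_1)+E(n_2))/E(n)$ exceeds a constant greater than one. So for a large constant $K$, the function $h=f+KE$ satisfies $h(n)\leq h(n_1)+h(n_2)$.

Let $M$ be large. If $h$ were negative on all integers in $[\delta M,M]$, we would have $h(n)\leq-\theta n$ there for some $\theta>0$. By induction this would hold for all larger $n$, which is impossible. Hence some $m\in[\delta M,M]$ has $f(m)\geq-KE(m)$. Taking $M=n/2$ and using~\eqref{eq: super}, we get
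$$
f(n)\geq f(n-m-d)-CE(n),\qquad n-m-d\leq(1-\delta/2)n.
$$
Iterating this inequality gives $f(n)\geq-CE(n)$.
\end{proof}

\section{Switches}\label{sec: switches}
From now on $n$ is large. A subset of $\Pset_n$ is \emph{negligible} if it has $O(\lambda^n\exp(-n^{0.51}))$ elements. By Theorem~\ref{thm: growth}, such a subset has $O(P_{n-1}/n)$ elements.

\subsection{Places for insertion}
We first find many places in a diagram that no isotopy can confuse.

\begin{lemma}\label{lem: rich}
All but $e^{o(n)}$ links in $\Pset_n$ have a minimal diagram with at least $n/\log^2n$ disjoint insoluble curves of length at most $\log^{0.9}n$ that bound pairwise different tangles.
\end{lemma}
Here each curve comes with a chosen side and a first endpoint.
\begin{proof}
Let $A=\log^{1.2}n$ and $r=\log^{0.8}n$. Let $D$ be a minimal diagram of $L\in\Pset_n$. We may assume that it has at least $A$ crossings.

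By the Lipton--Tarjan theorem~\cite{LT80}, removing $O(n/\sqrt r)$ vertices from $D$ leaves components with at most $r$ vertices. So the crossings split into connected parts of size at most $r$, with $O(n/\sqrt r)$ edges between parts. Take a spanning tree of $D$ that contains a spanning tree of each part. Its degrees are at most four, so it can be cut into subtrees with between $A$ and $5A$ vertices, which we call clusters. There are at most $n/A$ cuts, and each splits at most one part. The number of edges between clusters is therefore $O(n/\sqrt r+rn/A)=O(n/\log^{0.4}n)$.

Take a thin neighborhood of the subgraph induced by each cluster, and add all its complementary disks that contain no crossings. The boundaries are disjoint curves of length at most $20A$ and of total length $O(n/\log^{0.4}n)$. The regions between the curves form a tree. Each curve separates a cluster region from a region without crossings, and no region of the second kind is a leaf. So there are at most $2n/A$ curves.

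Fix an insoluble crossing. The inside of a curve is the side not containing it. Choose a first endpoint on each curve, and define its \emph{type} to be the tangle inside it. Order the curves so that inner ones come first, and call the first curve of each type its \emph{model}. Define the standard picture of a type recursively: take the region just inside its model and fill the holes with the standard pictures of their types. Fill the holes of the outermost region in the same way. We obtain a diagram $D^*$ of $L$ with a system of disjoint curves. It is minimal, because curves of the same type in $D$ enclose equally many crossings.

Call a type \emph{live} if some insoluble curve of this system has that type. If at least $n/\log^2n$ live types have length at most $\log^{0.9}n$, we are done. Otherwise there are $O(n/\log^{1.3}n)$ live types, since this also bounds the number of longer curves in $D$. In that case we record the following data.
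\begin{itemize}
\item The diagrams in the outermost region and in the regions just inside the live models, with their first endpoints. Together with the boundary curves these are connected plane maps, of total size $O(n/\log^{0.1}n)$.
\item The index of the type of each hole in these regions. This takes $O(n\log n/A)$ bits.
\item For each type that is not live, the pairing of its endpoints by strands. This takes $O(n\log A/\log^{0.4}n)$ bits.
\end{itemize}
In all we have used $o(n)$ bits. They determine $D^*$ outside the outermost curves whose types are not live, and they allow us to orient it consistently. These curves are soluble, and there is an insoluble crossing outside them. By Lemma~\ref{lem: soluble}, all generators inside each of them are equal. So the data determine $G(L)$ with its meridians, and by Lemma~\ref{lem: group} they determine $L$.
\end{proof}

\subsection{Definition of switches}
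Put
$$
k=\left\lceil\frac{\log n}{12\log\lambda}\right\rceil,\qquad a=\lceil3\log n\rceil,\qquad N=\lceil n^{0.665}\rceil,\qquad s=\lceil n^{0.585}\rceil.
$$
Let $\Lab$ be a largest subset of $\Pset_{2a}\setminus\Pset_a$ whose members have the same number of components. By Theorem~\ref{thm: growth},
\begin{equation}\label{eq: labels}
|\Lab|\geq\frac{P_{2a}-P_a}{2a}\geq\lambda^{2a}n^{-o(1)}.
\end{equation}

\begin{definition}
Let $U=S(k,2)$ and $V=S(k+3,1)$. A \emph{switch} is a block in which one point of $\alpha_2\cap\alpha_3$ is filled with $U$ or $V$, the other with $\tau(\Lambda)$ for some $\Lambda\in\Lab$, and the remaining three with $X$. We call $U$ or $V$ its \emph{state} and $\Lambda$ its \emph{label}.
\end{definition}

Each switch has $z$ or $z+2$ closed components, where $z>8$ depends only on $n$. Suppose that a prime link has three disjoint switches. Then every block with at most $z+2$ closed components is small. By Proposition~\ref{prop: unique}, all switches of this link are disjoint, and the five fillings of each are well defined. The label is the sublink formed by those closed components of the fillings that do not link their strands. So the label and the state are well defined too.

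To \emph{flip} a switch from $U$ to $V$, delete one trefoil of its stack and add three untwisted parallel copies of a ring. To flip it back, delete three rings and add a trefoil cable of a parallel copy of a ring, with the same handedness as the existing trefoil. The members of a stack can be permuted by isotopy, so the result does not depend on these choices. Flips preserve primality. They neither create nor destroy switches, because switches are disjoint both before and after a flip.

A switch is \emph{free} if no other switch has the same label. Flips preserve the set of free switches, and we identify each free switch by its label.

Fix a minimal diagram of each link. Every ring of a stack has linking number $\pm1$ with two different components, so it takes part in at least four crossings. A switch is \emph{short} if some ring of its stack $U$ or $V$ takes part in exactly four.

\begin{lemma}\label{lem: flip}
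Flipping $t$ short switches of $L$ from $U$ to $V$ gives a link with crossing number at most $\crn(L)+t$. Flipping $t$ short switches from $V$ to $U$ gives a link with crossing number at most $\crn(L)-t$.
\end{lemma}
\begin{proof}
A ring with four crossings has no self-crossings. Drawing a parallel copy along it costs $4$ crossings, and drawing a trefoil cable costs $11$. Deleting any ring of the stack saves at least $4$ crossings. Deleting a trefoil saves at least $11$, because it has at least three self-crossings and linking number $\pm2$ with two components. These two components lie in no switch's stack as closed components, so the savings add up. It remains to note that $3\cdot4-11=1$.
\end{proof}

\subsection{Switches in a typical link}
\begin{prop}\label{prop: many}
The links in $\Pset_n$ that do not have $2N$ disjoint switches form a negligible set.
\end{prop}
\begin{proof}
Let $t=2N$. Let $\mathcal X$ be the set of such links that satisfy the conclusion of Lemma~\ref{lem: rich}. For each $L\in\mathcal X$ fix a diagram and $M=\lceil n/\log^2n\rceil$ curves as in that lemma. Choose $t$ of these curves, and a label for each chosen curve. Add the curves as frames. On each frame insert a switch in state $U$ with the chosen label at the first vertex, and plain blocks at the other vertices. By Lemma~\ref{lem: frames}, we get a prime link $L'$. It consists of $L$ and some new components, and its diagram has at most $tg$ new crossings, where
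$$
g=4k+2a+O(\log^{0.9}n).
$$

We claim that each $L'$ arises in at most $n^{o(t)}$ ways. A switch of $L'$ that misses the new components is a switch of $L$, so there are fewer than $t$ of these. Any other switch contains a closed component that is new or links a new component. There are at most $2tg$ such components. So $L'$ has at most $(2g+1)t$ switches, and the inserted ones, with their markings, can be chosen in at most $(Cg)^t$ ways.

These choices determine the labels and the components coming from the frames. Each of the latter takes part in $O(\log^{0.9}n)$ crossings of the constructed diagram. It links a ring in every plain block that it passes through, and plain blocks are disjoint. So the plain blocks inserted on one frame, with their markings, can be chosen in $\exp(O(\log^{0.9}n))$ ways. We now know the graph, and hence $L$. Applying Lemma~\ref{lem: wall} to $L$ with one frame at a time, we find the tangles bounded by the frames, and hence the chosen curves. This proves the claim.

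Thus $|\mathcal X|\binom Mt|\Lab|^t\leq n^{o(t)}P_{n+tg}$. By Theorem~\ref{thm: growth} and~\eqref{eq: labels},
$$
|\mathcal X|\leq n^C\lambda^n\left(\lambda^{4k}\,t\,n^{-1+o(1)}\right)^t.
$$
The expression in parentheses is $n^{1/3+0.665-1+o(1)}$, which tends to zero.
\end{proof}

\begin{prop}\label{prop: typical}
Outside a negligible set, each link in $\Pset_n$ has at least $N$ free switches, and fewer than $s$ of its switches are not short.
\end{prop}
\begin{proof}
By Proposition~\ref{prop: many}, we may consider only links with at least $2N$ switches.

Suppose that at least $2s$ switches are not free. Choose $s$ of them so that each of their labels also occurs on an unchosen switch. In the chosen switches replace $\tau(\Lambda)$ by $X$, by deleting $\Lambda$ and the ties. We get a link in $\Pset_{n-as}$. By Proposition~\ref{prop: unique}, it has at most $n$ blocks of this new form. To recover the original link, it suffices to specify $s$ of them with their markings, and for each a switch whose label is to be copied. So the number of original links is at most
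$$
(Cn^2)^sP_{n-as}\leq n^C\lambda^n\left(Cn^2\lambda^{-a}\right)^s.
$$
Since $\lambda^a\geq n^3$, they form a negligible set. The other links have at least $2N-2s\geq N$ free switches.

Now suppose that $s$ switches are not short. Delete $k-1$ rings from the stack of each. A deleted ring has at least four crossings with retained components, and at least one further crossing. Either it has a fifth crossing with itself or a retained component, or it crosses another deleted ring at least twice. Counting each crossing between two deleted rings as one half for each, we save at least five crossings per ring. The new link is prime. The original is recovered by adding $k-1$ untwisted parallel copies to each of $s$ components. So the number of original links is at most
$$
\binom nsP_{n-5(k-1)s}\leq n^C\lambda^n\left(\frac{Cn^{7/12}}{s}\right)^s.
$$
Since $7/12<0.585$, this set is negligible too.
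\end{proof}

\section{Asymptotics of the numbers of prime links}\label{sec: asymptotics}
Put $\eta=n^{-1/13}$. Then
\begin{equation}\label{eq: scales}
s=o(\eta N),\qquad\eta^2N\geq n^{0.511}.
\end{equation}
Let $u=u(L)$ and $v=v(L)$ be the numbers of free switches of $L$ in the states $U$ and $V$.

\begin{lemma}\label{lem: balance}
Outside a negligible set, each link in $\Pset_n$ satisfies
$$
\frac{\lambda}{1+\eta}<\frac uv<\lambda(1+\eta).
$$
\end{lemma}
\begin{proof}
Let $\mathcal X$ be the set of links that satisfy the conclusion of Proposition~\ref{prop: typical} and have given values of $u$ and $v$. Let $t=\lfloor\theta\eta N\rfloor$, where $\theta>0$ is a small constant.

Suppose that $u\leq\lambda v/(1+\eta)$. Then $v\geq N/(1+\lambda)$. Flip any $t$ short free switches from $V$ to $U$. By Lemma~\ref{lem: flip}, we get a link in $\Pset_{n-t}$ with $u+t$ free switches in state $U$. This link and the labels of the flipped switches determine the original. Hence
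$$
|\mathcal X|\binom{v-s}{t}\leq P_{n-t}\binom{u+t}{t}.
$$
For small $\theta$, \eqref{eq: scales} gives $(u+t)/(v-s-t)\leq\lambda(1-\eta/2)$. Therefore $|\mathcal X|\leq n^C\lambda^ne^{-\eta t/2}$.

Suppose that $u\geq\lambda(1+\eta)v$. Then $u\geq N/2$. Flipping in the other direction gives
$$
|\mathcal X|\binom{u-s}{t}\leq P_{n+t}\binom{v+t}{t}.
$$
Here $(v+t)/(u-s-t)\leq\lambda^{-1}(1-\eta/2)$, and the same bound on $|\mathcal X|$ follows. It remains to sum over the $O(n^2)$ pairs $(u,v)$ and use~\eqref{eq: scales}.
\end{proof}

\begin{thm}\label{thm: main}
As $n\to\infty$,
$$
\frac{P_{n+1}}{P_n}=\lambda+O\left(n^{-1/13}\right)\qquad\text{and}\qquad\frac{\ell_{n+1}}{\ell_n}=\lambda+O\left(n^{-1/13}\right).
$$
\end{thm}
\begin{proof}
Let $\mathcal R\subset\Pset_n$ be the set of links that satisfy the conclusions of Proposition~\ref{prop: typical} and Lemma~\ref{lem: balance}. Its complement has $O(P_{n-1}/n)$ elements. For links in $\mathcal R$ we have $u,v\geq N/C$.

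Take $L\in\mathcal R\cap\Pset_{n-1}$ and flip one short free switch from $U$ to $V$. There are at least $u(L)-s$ choices. Each gives a link $L'\in\Pset_n$ with $v(L')=v(L)+1$, and a given $L'$ arises at most $v(L')$ times. Giving each flip the weight $1/v(L')$, we obtain
$$
P_n\geq\sum_{L\in\mathcal R\cap\Pset_{n-1}}\frac{u(L)-s}{v(L)+1}\geq\lambda(1-C\eta)P_{n-1}.
$$
Flipping one short free switch of a link in $\mathcal R$ from $V$ to $U$ gives a link in $\Pset_{n-1}$. In the same way,
$$
P_{n-1}\geq\sum_{L\in\mathcal R}\frac{v(L)-s}{u(L)+1}\geq\lambda^{-1}(1-C\eta)P_n.
$$
This proves the first statement. Since $\ell_n=P_n-P_{n-1}$ and $\lambda>1$,
$$
\frac{\ell_{n+1}}{\ell_n}=\frac{P_{n+1}/P_n-1}{1-P_{n-1}/P_n}=\frac{\lambda-1+O(\eta)}{1-\lambda^{-1}+O(\eta)}=\lambda+O(\eta).
$$
\end{proof}

\begin{corollary}\label{cor: main}
For all sufficiently large $n$ we have $\ell_{n+1}>6\ell_n$. Moreover, $\ell_n=\lambda^ne^{O(\sqrt n\log n)}$, so $\sqrt[n]{\ell_n}\to\lambda$.
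\end{corollary}
\begin{proof}
The first statement holds because $\lambda>6.14$. The second follows from Theorem~\ref{thm: growth}, since $\ell_n/P_n\to1-\lambda^{-1}$.
\end{proof}

\begin{remark}\label{rmrk: knots}
Lemma~\ref{lem: flip} and Proposition~\ref{prop: typical} rely on the fact that a component can be erased from any diagram, together with all its crossings. We know no such operation that stays within the class of knots. We also have no explicit value of $n$ from which $\ell_n$ increases.
\end{remark}

\begin{thebibliography}{BM19}
\bibitem[Ada94]{A94} C.~C. Adams, \emph{The Knot Book}, W.~H. Freeman, 1994.
\bibitem[Arg26]{A26} I.~Argunov, \emph{Two-weight enumeration and uniform ratio limits for closed meanders}, arXiv:2611.35290.
\bibitem[Bel21]{B21} Yu.~Belousov, \emph{Prime factorization of meanders}, arXiv:2112.10289.
\bibitem[BM19]{BM19} Yu.~Belousov and A.~Malyutin, \emph{Hyperbolic knots are not generic}, arXiv:1908.06187.
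\bibitem[BS87]{BS87} F.~Bonahon and L.~Siebenmann, \emph{The characteristic toric splitting of irreducible compact 3-orbifolds}, Math. Ann. 278 (1987), 441--479.
\bibitem[Cha16]{C16} H.~Chapman, \emph{Asymptotic laws for random knot diagrams}, arXiv:1608.02638.
\bibitem[Cha18]{C18} H.~Chapman, \emph{On the structure and scarcity of alternating knots}, arXiv:1804.09780.
\bibitem[ES87]{ES87} C.~Ernst and D.~W. Sumners, \emph{The growth of the number of prime knots}, Math. Proc. Cambridge Philos. Soc. 102 (1987), 303--315.
\bibitem[Hem76]{H76} J.~Hempel, \emph{3-Manifolds}, Princeton University Press, 1976.
\bibitem[JS79]{JS79} W.~Jaco and P.~Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no.~220.
\bibitem[Kes63]{K63} H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963), 960--969.
\bibitem[Lac16]{L16} M.~Lackenby, \emph{Elementary knot theory}, arXiv:1604.03778.
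\bibitem[Lic81]{L81} W.~B.~R. Lickorish, \emph{Prime knots and tangles}, Trans. Amer. Math. Soc. 267 (1981), 321--332.
\bibitem[LT80]{LT80} R.~J. Lipton and R.~E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980), 615--627.
\bibitem[Mad99]{M99} N.~Madras, \emph{A pattern theorem for lattice clusters}, Ann. Comb. 3 (1999), 357--384.
\bibitem[Mil86]{M86} G.~L. Miller, \emph{Finding small simple cycle separators for 2-connected planar graphs}, J. Comput. System Sci. 32 (1986), 265--279.
\bibitem[ST98]{ST98} C.~Sundberg and M.~Thistlethwaite, \emph{The rate of growth of the number of prime alternating links and tangles}, Pacific J. Math. 182 (1998), 329--358.
\bibitem[Sto04]{S04} A.~Stoimenow, \emph{On the number of links and link polynomials}, Q. J. Math. 55 (2004), 87--98.
\bibitem[Wal68]{W68} F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968), 56--88.
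\bibitem[Wel92]{W92} D.~J.~A. Welsh, \emph{On the number of knots and links}, Colloq. Math. Soc. J\'anos Bolyai 60 (1992), 713--718.
\end{thebibliography}
\end{document}
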